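\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\Qlb}{\overline{\mathbf{Q}}_l}
\newcommand{\Zlb}{\overline{\mathbf{Z}}_l}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\Art}{Art}
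\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}

\begin{document}

\title[Raising the level modulo prime powers]{Raising the level of automorphic representations of $\GL_N$ of unitary type modulo prime powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that a sum of cuspidal representations of unitary type which are Steinberg at a place $w$, and which satisfy the level-raising condition there modulo an ideal of $\Zlb$, is congruent modulo that same ideal, after a $w$-split soluble base change, to a single cuspidal representation with a Steinberg component above $w$. No hypothesis is made on $l$ or on the residual representation.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

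\textbf{Context.} Fix a prime $l$ and an isomorphism $\iota : \Qlb \to \bC$, and let $\fm$ be the maximal ideal of $\Zlb$. Under mild conditions, Ribet \cite{Rib84} showed that a weight 2 newform satisfying $\iota^{-1}(a_p) \equiv \pm (p+1)$ modulo $\fm$ is congruent modulo $\fm$ to a newform which is Steinberg at $p$. If the first congruence holds modulo a smaller ideal $\fa$, one would like the second to do so too. In fixed weight and level this is false (see \cite[\S 4.5]{Tai10} and \cite{Tor18}). What one finds instead is a `weak' eigenform with coefficients modulo $\fa$, which need not lift to an eigenform in characteristic 0 \cite{Tsa17, Tor18}. Genuine lifts can be constructed by Galois deformation theory, given hypotheses on the residual representation and auxiliary ramified primes \cite{Cam18, Nik26}.

For $\GL_N$ over a CM field $E$, the case needed for applications to functoriality is that of a sum $\pi = \pi_1 \boxplus \dots \boxplus \pi_k$ of conjugate self-dual cuspidal representations, each a twist of the Steinberg representation at a place $w$. Anastassiades and Thorne \cite[Theorem 1.1]{AT} raise the level of such a $\pi$ modulo $\fm$, over a biquadratic extension of $E$, when there are two summands of equal rank and $\overline{r}_\iota(\pi)$ is not a twist of $1 \oplus \epsilon^{-1} \oplus \dots \oplus \epsilon^{1-N}$. Thorne \cite{Tho22}, improving on \cite{Tho14}, allows unequal ranks when $\pi$ is ordinary of parallel weight and $\overline{r}_\iota(\pi)$ is generic at an auxiliary place. Yang \cite{Yan25} treats places where $\pi$ is unramified, in banal characteristic and again under a genericity hypothesis. All of these theorems produce congruences modulo $\fm$.

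\textbf{The results of this paper.} We prove a level-raising theorem modulo an arbitrary ideal, for any number of summands of any ranks. The following is part of Theorem \ref{thm_main}.

\begin{theorem}\label{thm_intro}
Let $E$ be a CM field, $w \nmid l$ a finite place of $E$, and $\fa \subset \fm$ a non-zero ideal of $\Zlb$. Let $N = n_1 + \dots + n_k$, and for each $i$ let $\pi_i$ be a conjugate self-dual, cuspidal automorphic representation of $\GL_{n_i}(\bA_E)$. Suppose that:
\begin{enumerate}
\item Each $\pi_i |\cdot|^{(n_i - N)/2}$ is regular algebraic. Let $\rho_i : G_E \to \GL_{n_i}(\Zlb)$ be any integral model of its Galois representation.
\item There are unramified characters $\xi_i$ such that $\pi_{i, w} \cong \St_{n_i}(\xi_i)$ and
\begin{equation}\label{eqn_LR}
\iota^{-1}\left( q_w^{-(n_i + n_{i+1})/2} \, \xi_i(\varpi_w) / \xi_{i+1}(\varpi_w) \right) \equiv 1 \bmod \fa \qquad (1 \leq i < k).
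\end{equation}
\end{enumerate}
Then there exist a soluble CM extension $E' / E$ in which $w$ splits completely, a place $w' | w$, and a regular algebraic, conjugate self-dual, cuspidal automorphic representation $\Pi$ of $\GL_N(\bA_{E'})$ such that $\Pi_{w'}$ is an unramified twist of $\St_N$ and, in a suitable basis,
\[ r_\iota(\Pi) \equiv (\rho_1 \oplus \dots \oplus \rho_k)|_{G_{E'}} \bmod \fa. \]
\end{theorem}

The depth of the congruence cannot be improved. If $l \nmid \prod_{i=1}^N (q_w^i - 1)$, then the conclusion implies (\ref{eqn_LR}) for some ordering of the $\pi_i$, so the theorem gives a necessary and sufficient condition. For the remaining $l$, this converse holds up to a constant depending only on $N$ and $q_w$.

We also prove two variants. If (\ref{eqn_LR}) holds modulo $l^e \fa$, where $e$ depends only on $(E, w, l)$, then $E'/E$ may be taken biquadratic, as in \cite{AT}, and often trivial. If $w$ is not required to split in $E'$, then (\ref{eqn_LR}) may be dropped and congruences exist to every depth. Taking the $\pi_i$ to be equal Hecke characters, one obtains for example cuspidal representations of every rank which have a Steinberg component, and whose Galois representations are scalar modulo a prescribed power of $l$.

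Unlike \cite[Theorem 5.1]{AT}, our theorem does not preserve the weight. We do not know if the weight can be preserved modulo a general ideal $\fa$, or if a biquadratic extension suffices without the loss of $l^e$.

We now describe the proof. Following an idea of Thorne \cite{Tho22}, we twist the $\rho_i$ by $l$-adic characters $\psi_i$ chosen so that (\ref{eqn_LR}) becomes an equality. There are then two things to do.

The first is to show that if the weights of the $\psi_i$ lie in $\bZ_l$, then $\oplus_i \rho_i \otimes \psi_i$ is a uniform limit of cuspidal representations which are Steinberg at $w$ (Theorem \ref{thm_limit}). A result of this kind for $\GL_2$ is due to Newton \cite{New11}. As in \cite{Tho14, Tho22}, Ihara's lemma is replaced by a vanishing theorem for a Shimura variety uniformized by Drinfeld space. To avoid residual hypotheses, we run Boyer's proof of vanishing \cite{Boy19} so that it yields a fixed Hecke operator annihilating the cohomology below the middle degree. A bound of this shape for quasi-split unitary groups appears in \cite{ACa26}.

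The second is to find characters $\psi_i$ which have weights in $\bZ_l$ \emph{and} are trivial modulo $\fa$. This is the main new ingredient (Proposition \ref{prop_lossless}). Over $E$ such characters need not exist, since $\Frob_w$ may be highly divisible in the Galois group of the anticyclotomic tower. We start instead from a tamely ramified character of finite order, and construct a cyclic extension over which it becomes unramified and accounts for almost all of a suitable quotient of the class group. Over this extension it can be approximated by logarithms of algebraic Hecke characters.

\textbf{Organization of this paper.} In \S \ref{sec_local} we collect the local representation theory we need, and in \S \ref{sec_characters} we construct the twisting characters. In \S \ref{sec_unitary} we introduce a definite unitary group and prove the vanishing theorem. This is applied in \S \ref{sec_limits} to construct limits of Steinberg representations. The main theorem and its converse are proved in \S \ref{sec_main}.

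\textbf{Notation.} We follow the notation of \cite{AT}. Frobenius elements are geometric, and correspond to uniformizers under the Artin map. We use this map to regard characters of $G_E$ as characters of the id\`ele class group, and to evaluate them on ideals at which they are unramified. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. If $E$ is a CM field, then $F$ is its maximal totally real subfield and $c$ is complex conjugation. We write $v$ and $p$ for the places of $F$ and $\bQ$ below $w$, and put $q = q_w$. An extension is soluble if it is Galois with soluble Galois group, and $w$-split if $w$ splits completely in it.

RACSDC stands for regular algebraic, conjugate self-dual, cuspidal. Such a representation $\pi$ is tempered, and $r_\iota(\pi)$ satisfies local-global compatibility, including monodromy, at the places prime to $l$ \cite{Car12}. We also write $r_\iota$ for the Galois representations of algebraic twists of such $\pi$. We use soluble base change \cite{AC89}, which preserves cuspidality in the presence of a Steinberg component.

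\section{Recollections on generalized Steinberg representations}\label{sec_local}

Let $N \geq 2$. In this section representations of $\GL_N(E_w)$ have coefficients in $\Qlb \cong \bC$. Let $G^0 \subset \GL_N(E_w)$ be the subgroup of elements whose determinant is a unit. A closed chamber is a fundamental domain for the action of $G^0$ on the Bruhat--Tits building. Let $I \subset G^0$ be its stabilizer, an Iwahori subgroup, and let $K_f \supset I$ be the stabilizer in $G^0$ of a face $f$. Let $\cH$ be the Iwahori--Hecke algebra of $\GL_N(E_w)$ over $\bZ_l$, and $e_f \in \cH[1/l]$ the idempotent attached to $K_f$.

If $M$ is an $\cH$-module without $l$-torsion, we define a complex in degrees $0, \dots, N-1$ by
\[ C^a(M) = \bigoplus_{\dim f = a} M \cap e_f M[1/l], \]
the differentials being the simplicial alternating sums of inclusions. We write $H^a(M)$ for its cohomology. The functor $C^\bullet$ is additive, and is exact on $\cH[1/l]$-modules. If $\sigma$ is a smooth representation, then $H^a(\sigma^I)$ is the smooth cohomology $H^a(G^0, \sigma)$. We let $\cH$ act on duals through the anti-involution $[IgI] \mapsto [I g^{-1} I]$.

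For a standard parabolic subgroup $P$, let $v_P$ be the quotient of $C^\infty(P \backslash \GL_N(E_w))$ by the sum of the corresponding spaces for the parabolics strictly containing $P$. Let $s(P)$ be the semisimple rank of the Levi factor of $P$. If $s(P) = 0$ then $v_P = \St_N$. We call an unramified twist of $v_P$ with $s(P) = 1$ \emph{nearly Steinberg}. The dual of a nearly Steinberg representation is nearly Steinberg.

\begin{proposition}\label{prop_local}
\begin{enumerate}
\item The representation $v_P$ is irreducible. The space $H^a(v_P^I)$ has dimension 1 if $a = N - 1 - s(P)$, and is zero otherwise.
\item Let $N = n_1 + n_2$ and let $\xi_1, \xi_2$ be unramified characters. The normalized induction $\St_{n_1}(\xi_1) \times \St_{n_2}(\xi_2)$ is irreducible unless $\xi_1(\varpi_w) / \xi_2(\varpi_w)$ lies in a certain finite set. If this ratio is $q^{N/2}$, then the induction has length two. Its constituents are an unramified twist of $\St_N$ and the representation $\St_{n_1}(\xi_1) \boxplus \St_{n_2}(\xi_2)$, which is nearly Steinberg.
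\end{enumerate}
\end{proposition}
\begin{proof}
See \cite[Ch. X, \S\S 2, 4]{BW} and \cite[\S\S 2, 9]{Zel80}.
\end{proof}

The next lemma is a variant of the argument of \cite[\S 4]{Tho14}.

\begin{lemma}\label{lem_local}
Let $M$ be a non-zero finite-dimensional $\cH \otimes \Qlb$-module. Suppose that each Jordan--H\"older factor comes either from an unramified twist of $\St_N$ or from a nearly Steinberg representation, and that there are at least as many factors of the second kind as of the first. Then $H^{N-2}(M) \neq 0$ or $H^{N-2}(M^\vee) \neq 0$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop_local}, every subquotient of $M$ or $M^\vee$ has cohomology only in degrees $N-2$ and $N-1$. Taking Euler characteristics gives $\dim H^{N-1}(M) \leq \dim H^{N-2}(M)$. Suppose that $H^{N-2}(M) = 0$, so that $H^{N-1}(M) = 0$. Since $H^{N-1}$ is right exact, an irreducible quotient $Q$ of $M$ must be of the second kind. Then $H^{N-2}(Q^\vee)$ is non-zero, and it injects into $H^{N-2}(M^\vee)$.
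\end{proof}

\section{Anticyclotomic characters}\label{sec_characters}

Let $E$ be a CM field and $\tau : E \to \Qlb$ an embedding. If $\fb$ is a fractional ideal prime to $l$, choose $h \geq 1$ such that $\fb^h = (b)$ is principal, and set
\[ \kappa_\tau(\fb) = h^{-1} \log \tau(b / b^c). \]
This is well-defined, since $b / b^c$ is a root of unity when $b$ is a unit. By class field theory, $\kappa_\tau$ comes from a continuous homomorphism $G_E \to \Qlb$ which is unramified outside $l$ and is given on $l$-adic units by $x \mapsto -\log \tau(x / x^c)$. We have $\kappa_\tau^c = \kappa_{\tau c} = -\kappa_\tau$. If $E' / E$ is a CM extension, then $\kappa_\tau|_{G_{E'}} = \sum_{\tau' | \tau} \kappa_{\tau'}$, and $\kappa_{\tau'}(\fb \cO_{E'}) = \kappa_\tau(\fb)$ for each $\tau' | \tau$.

Let $\cX(E) = \sum_\tau \bZ_l \kappa_\tau$. We define $\Psi(E)$ to be the group of continuous characters $\psi : G_E \to \Zlb^\times$, unramified outside $l$, such that $\psi \psi^c = 1$ and $\log \psi \in \cX(E)$. Restriction maps $\Psi(E)$ to $\Psi(E')$.

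\subsection{Statements}

The interest of $\Psi(E)$ is that its elements are limits of algebraic characters.

\begin{lemma}\label{lem_algebraic}
Let $\Phi$ be a set of representatives for the embeddings $E \to \Qlb$ modulo $c$, and let $\psi \in \Psi(E)$. Then $\psi$ is the uniform limit of a sequence of characters $\psi_j \in \Psi(E)$ attached to algebraic Hecke characters of bounded conductor. For each $j$, the Hodge--Tate weights of $\psi_j$ at the embeddings in $\Phi$ may be required to lie below any given bound.
\end{lemma}
\begin{proof}
Write $\log \psi = \sum_{\tau \in \Phi} s_\tau \kappa_\tau$. Choose integers $s_{\tau, j}$, as negative as desired, which converge $l$-adically to $s_\tau$. After discarding finitely many $j$, we can define $\psi_j = \psi \exp( \sum_\tau (s_{\tau, j} - s_\tau) \kappa_\tau)$. On an open subgroup of the $l$-adic units which is independent of $j$, we have $\psi_j(x) = \prod_\tau \tau(x / x^c)^{-s_{\tau, j}}$. The lemma follows.
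\end{proof}

Let $V_w \subset \Qlb$ be the $\bQ_l$-span of the numbers $\kappa_\tau(\Frob_w)$.

\begin{lemma}\label{lem_bounded_loss}
Suppose that $E$ contains an imaginary quadratic field $E_0$ in which $l$ and $p$ split.
\begin{enumerate}
\item Let $\chi : G_E \to \Zlb^\times$ be an algebraic character, unramified at $w$, such that $\chi \chi^c$ is a power of $\epsilon$. Then $V_w$ contains $\bQ_l$ and $\log \chi(\Frob_w)$.
\item There is an integer $e = e(E, w, l)$ with the following property. If $\fa \subset \Zlb$ is an ideal, $z \in 1 + l^e \fa$ and $\log z \in V_w$, then there exists $\psi \in \Psi(E)$ such that $\psi(\Frob_w) = z$ and $\psi \equiv 1 \bmod \fa$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\tau_0 : E_0 \to \bQ_l$ be an embedding. Since $p$ splits in $E_0$, the number $\sum_{\tau | \tau_0} \kappa_\tau(\Frob_w)$ is a non-zero rational multiple of the logarithm of an element of $\bZ_l^\times$ of infinite order. Hence $\bQ_l \subset V_w$. The character $\chi / \chi^c$ is algebraic and conjugate self-dual, so its logarithm agrees with an integral combination of the $\kappa_\tau$ on the $l$-adic units, and therefore everywhere. As $\chi^2 = (\chi / \chi^c) (\chi \chi^c)$, this proves (1).

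For (2), choose a linear section $s : V_w \to \cX(E)[1/l]$ of evaluation at $\Frob_w$. These spaces are finite-dimensional. We can therefore choose $e \geq 2$ such that $s(V_w \cap l^e \Zlb) \subset \cX(E)$ and such that each $s(y)$ takes values in $l^{2-e} y \Zlb$. Then $\psi = \exp(s(\log z))$ has the required properties.
\end{proof}

After a $w$-split extension, both the constant $e$ and the condition on $\log z$ can be removed.

\begin{proposition}\label{prop_lossless}
Suppose that $w$ is split over $F$. Let $z \in 1 + \fm$ and $r \geq 2$. Then there exist a $w$-split soluble CM extension $E' / E$, a place $w' | w$, and a character $\psi \in \Psi(E')$ such that
\[ \psi(\Frob_{w'}) = z \quad \text{and} \quad \psi(G_{E'}) \subset z^{\bZ} \cdot (1 + l^r \Zlb). \]
\end{proposition}

\subsection{A computation in genus theory}

We now prove Proposition \ref{prop_lossless}. Let $K / \bQ_l$ be a finite Galois extension containing $z$ and the images of all embeddings of $F$. By \cite[Lemma 4.1.2]{CHT}, there is a totally real soluble extension $F_1 / F$ in which the $p$-adic places split completely, and whose $l$-adic completions are isomorphic to $K$. Let $L$ be the compositum of $F_1$ with an imaginary quadratic field which is split at $l$ and $p$, and is ramified at some prime that is unramified in $F_1$. Then $L / F_1$ is ramified at a finite place $\mathfrak{r} \nmid lp$.

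Fix a place of $EL$ above $w$, and let $\fw$ be the place of $L$ below it. Fix $\tau : L \to K$, and put $\kappa = \kappa_\tau$ and $\cV = \kappa(G_L)$. Then $\cV$ is a $\bZ_l$-lattice in $K$ containing $\log \cO_K^\times$. We shall make a construction for each $m \geq 1$, and then take $m$ large. Characters of finite order are written additively.

\emph{Step 1: a ramified character $\gamma$.} Let $T$ be a finite $c$-stable set of places of $L$, containing those above $lp\infty$, such that $\cO_{L, T}$ has class number 1. Let $L_\infty$ be obtained from $L$ by adjoining all $l$-power roots of all elements of $\cO_{L, T}^\times$.

We claim that $\kappa(G_{L_\infty})$ is open in $K$. Since $\epsilon^c = \epsilon$ and $\kappa^c = -\kappa$, the image of $G_{L(\mu_{l^\infty})}$ contains $2 \cV$. The group $\Gal(L_\infty / L(\mu_{l^\infty}))$ is a finite product of copies of $\bZ_l(1)$, so has finite $G_L$-coinvariants. This proves the claim. We can thus choose $g' \in G_{L_\infty}$ such that $y = -\kappa(g')$ generates a normal basis of $K / \bQ_l$.

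Let $g$ be an element of the inertia group at $\fw$ which generates its maximal pro-$l$ quotient. It fixes $\mu_{l^\infty}$, and $\kappa(g) = 0$. For a suitable identification $\mu_{l^m} \cong \bZ / l^m$, its Kummer character on $\cO_{L, T}^\times$ is $-\val_\fw$. By the Chebotarev density theorem, there is a prime $\fq \notin T$ of $L$, split over $F_1$, with an arithmetic Frobenius element so close to $gg'$ that:
\begin{itemize}
\item $\mu_{l^m} \subset L_\fq$, and the power residue symbol $k(\fq)^\times \twoheadrightarrow \bZ / l^m$ restricts to $-\val_\fw$ on $\cO_{L, T}^\times$;
\item $\kappa(\fq) \equiv y \bmod l^m \cV$.
\end{itemize}
The id\`ele class group of $L$ is $(\prod_{x \in T} L_x^\times \times \prod_{x \notin T} \cO_{L_x}^\times) / \cO_{L, T}^\times$. The sum of $\val_\fw$ and the power residue symbol therefore defines a character $\delta : G_L \to \bZ / l^m$. Put $\gamma = \delta - \delta^c$. Then $\gamma^c = -\gamma$ and $\gamma(\fw) = 1$. Moreover $\gamma$ is unramified outside $\fq \fq^c$, and is surjective on inertia at $\fq$.

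\emph{Step 2: a cyclic extension $L'$.} Let $\fq_0$ be the place of $F_1$ below $\fq$, and define a character of $F_{1, \fq_0}^\times = L_\fq^\times$ by
\[ \chi_0 = \gamma|_{L_\fq^\times} - \val_\fq : L_\fq^\times \to \bZ / l^m. \]
Let $T'$ be a finite set of places of $F_1$, containing $\fq_0$ and those above $lp\infty$ but not $\mathfrak{r}$, such that $\cO_{F_1, T'}$ has class number 1. Since $\mu_{l^m} \subset L_\fq$, the character $\chi_0$ kills every $T'$-unit which is an $l^m$-th power in $F_1(\mu_{l^m})$. By Kummer theory and the Chebotarev density theorem, there is a prime $\fq_1 \notin T'$ of $F_1$, split in $F_1(\mu_{l^m})$, whose power residue symbol restricts to $-\chi_0$ on $\cO_{F_1, T'}^\times$. The Kummer extension used here is unramified at $\mathfrak{r}$, hence linearly disjoint from $L$. We may therefore take $\fq_1$ inert in $L$.

As in Step 1, we obtain a character $\chi : G_{F_1} \to \bZ / l^m$ which is unramified outside $\fq_0 \fq_1$, equal to $\chi_0$ at $\fq_0$, and trivial at the places above $lp\infty$. Let $L' / L$ be the extension cut out by $\chi|_{G_L}$, and let $\Delta = \Gal(L' / L)$. Then $L'$ is CM, $\Delta$ is cyclic of order $l^m$, the places above $lp$ split completely in $L'$, and $\fq \cO_{L'} = \fQ^{l^m}$ for a prime $\fQ$. Since $\chi_0$ kills the norms from $L'_\fQ$, the character $\gamma|_{G_{L'}}$ equals $\val_\fQ$ at $\fQ$. It is therefore everywhere unramified, and $\gamma(\fQ) = 1$.

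\emph{Step 3: a bound on the class group.} Define $\bZ_l[\Delta]$-modules
\[ A = (\mathrm{Cl}(L') \otimes \bZ_l) / (1 + c), \qquad B = A / \langle \fQ \rangle. \]
We claim that the order of the coinvariants $B_\Delta$ divides $l^{d}$, for an integer $d$ independent of $m$.

Let $h$ be the class number of $L$, and let $\eta : B_\Delta \to \bQ / \bZ$ be a character. We view it as an unramified, $\Delta$-invariant character of $G_{L'}$ with $\eta^c = -\eta$. As $\Delta$ is cyclic, it extends to a character $\widetilde{\eta}$ of $G_L$. Then $\eta' = \widetilde{\eta} - \widetilde{\eta}^c$ extends $2 \eta$. On inertia at $\fq_1$, the character $\widetilde{\eta}$ agrees with a character of $\Delta$. Since $c$ fixes $\fq_1$ and centralizes $\Delta$, it follows that $\eta'$ is unramified at $\fq_1$, and so outside $\fq \fq^c$.

Since $\eta(\fQ) = 0$, the character $\eta'$ kills the norms from $L'_\fQ$. Thus $\eta'|_{L_\fq^\times} = b \chi_0$ for some $b \in l^{-m} \bZ / \bZ$. Now $\eta' - b \gamma$ is negated by $c$, and equals $-b \val_\fq$ at $\fq$. It is therefore everywhere unramified, and so is killed by $h$. This gives $hb = 0$, then $h \eta' = 0$, and finally $2 h \eta = 0$.

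We have shown that $2h$ kills $B_\Delta$. Moreover, $B_\Delta$ is a subgroup of the Galois group of an abelian $l$-extension of $L$ which is unramified outside $\fq$, $\fq^c$, $\fq_1$. The inertia groups at these three primes are cyclic, so $B_\Delta$ can be generated by $h + 3$ elements. This proves the claim.

The formation of Fitting ideals commutes with base change along the augmentation $\bZ_l[\Delta] \to \bZ_l$. Consequently there is an element $\theta = \sum_{\sigma \in \Delta} \theta_\sigma \sigma$ of augmentation $l^d$ in the Fitting ideal of $B$. It annihilates $B$.

\emph{Step 4: lifting $\gamma$.} Suppose that $m > d$. Extend $\tau$ to $\tau' : L' \to K$, and put
\[ \phi_m = l^{m-d} \sum_{\sigma \in \Delta} \theta_\sigma \kappa_{\tau' \sigma} \in l^{m-d} \cX(L'). \]
The maps $\gamma$ and $\kappa_{\tau'}$ induce homomorphisms $A \to \bZ / l^m$ and $A \to K / \cV$, the first of which is $\Delta$-invariant. Let $\fb$ be an ideal of $L'$ prime to $l$. Then $\theta \fb = a \fQ$ in $A$ for some integer $a$. Applying the two homomorphisms gives
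\[ l^d \gamma(\fb) \equiv a \bmod l^m, \qquad \sum_\sigma \theta_\sigma \kappa_{\tau' \sigma}(\fb) \equiv a l^{-m} \kappa(\fq) \bmod \cV. \]
Hence $\phi_m \equiv \gamma \cdot y \bmod l^{m-d} \cV$ on Frobenius elements, and so on all of $G_{L'}$.

Let $w'$ be a place of $EL'$ above our fixed place of $EL$, and let $\fw'$ be the place of $L'$ below it. Then $\gamma(\fw') = 1$, so $y_m = \phi_m(\fw')$ is congruent to $y$ modulo $l^{m-d} \cV$. For $m$ large, $y_m$ generates a normal basis, and there is a unique $s_m \in \bQ_l[\Gal(K / \bQ_l)]$ with $s_m y_m = \log z$. The $s_m$ converge as $m \to \infty$, so have bounded denominators. Composition with elements of $\Gal(K / \bQ_l)$ permutes the generators of $\cX(L')$. For $m$ large enough, $\phi = s_m \circ \phi_m$ therefore satisfies
\[ \phi \in \cX(L'), \qquad \phi(\fw') = \log z, \qquad \phi \equiv \gamma \cdot \log z \bmod l^r \cO_K. \]
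We can also assume that $z^{l^m} \in 1 + l^r \cO_K$. For $x \in G_{L'}$, choose an integer $a$ lifting $\gamma(x)$, and set
\[ \psi(x) = z^a \exp( \phi(x) - a \log z ). \]
This is independent of $a$, and defines a character $\psi \in \Psi(L')$ with values in $z^\bZ (1 + l^r \cO_K)$, such that $\psi(\fw') = z$. The completions of $L'$ at $\fw'$ and of $EL'$ at $w'$ both equal $F_v$. We may therefore take $E'$ to be the Galois closure of $EL' / E$, and restrict $\psi$ to $G_{E'}$. This proves Proposition \ref{prop_lossless}. \qed

\section{Automorphic forms on a definite unitary group}\label{sec_unitary}

In this section and the next we make the following assumptions:
\begin{itemize}
\item $E$ contains an imaginary quadratic field $E_0$ in which $l$ and $p$ split.
\item $E / F$ is unramified at all finite places. In particular, $[F : \bQ]$ is even.
\item $S$ is a finite set of finite places of $F$, all split in $E$, which contains $v$ and the $l$-adic places.
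\end{itemize}
We fix an embedding $E_0 \to \bQ_l$, and let $\Phi$ be the set of embeddings $E \to \Qlb$ extending it. Let $N \geq 2$, and let $G$ be the unitary group over $F$ of the standard Hermitian form on $E^N$. It is compact at the infinite places and quasi-split at the finite places. We identify $G(F_v)$ with $\GL_N(E_w)$, and similarly at other split places, using above $l$ the places of $E$ induced by $\Phi$.

\subsection{Base change and descent}

\begin{proposition}\label{prop_classification}
\begin{enumerate}
\item Every automorphic representation $\sigma$ of $G(\bA_F)$ has a base change to $\GL_N(\bA_E)$, which is a regular algebraic isobaric sum of conjugate self-dual discrete representations. It agrees with $\sigma$ at split places, and is unramified where $\sigma$ is. Its Galois representation $r_\iota(\sigma)$ is unramified at the places prime to $l$ where $\sigma$ is unramified, and satisfies local-global compatibility at the split places prime to $l$.
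\item There is a choice of hyperspecial subgroups $U_x \subset G(F_x)$ at the inert places, almost all standard, with the following property. Let $\pi_1, \pi_2$ be conjugate self-dual cuspidal representations, unramified outside $S$, such that $\pi_1 \boxplus \pi_2$ is regular algebraic of rank $N$. Suppose that for each $\tau \in \Phi$, the Hodge--Tate weights coming from $\pi_1$ are all less than those coming from $\pi_2$. Then $\pi_1 \boxplus \pi_2$ is the base change of an automorphic representation $\sigma$ of $G(\bA_F)$ with $\sigma_x^{U_x} \neq 0$ for all inert $x$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1), see \cite[Corollaire 5.3]{Lab11} and \cite[\S 1]{NT21}. For (2) we use Arthur's multiplicity formula for generic parameters of unitary groups of Hermitian spaces (\cite[Theorem 1.7.1]{KMSW}, \cite[\S 2]{CZ}). It rests on \cite{Mok15}, whose remaining inputs are supplied by \cite{AGIKMS, Hal26}. The formula says that a member of the global packet is automorphic if and only if the product of its local characters is trivial on the global component group.

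Regular algebraicity forces $\pi_1$ and $\pi_2$ to have the parity required of the summands of a parameter for $G$. Fix a quasi-split Hermitian space over $E_0$ of rank $N$ and determinant $\pm 1$, together with a Whittaker datum over $\bQ$, and extend scalars to $F$. Since $-1$ is a local norm, this space is isomorphic to the standard one at every finite place $x$ of $F$. We take $\sigma_x$ to be the generic member of its packet, whose character is trivial. When $x$ is inert, the parameter is tempered and unramified, so $\sigma_x$ is spherical for a hyperspecial subgroup $U_x$ depending only on the Whittaker datum \cite{CS80}.

At an infinite place the packet of the compact group is a singleton. The local component group has a basis $e_1, \dots, e_N$ indexed by the Hodge--Tate weights, in increasing order, at the corresponding $\tau \in \Phi$. The local character is $e_i \mapsto \pm (-1)^i$. The sign depends only on the Whittaker datum and the Hermitian form, so is the same at all infinite places. Our hypothesis on the weights shows that all infinite places contribute the same quadratic character of the global component group. There is an even number of them, so $\otimes_x \sigma_x$ is automorphic.
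\end{proof}

\subsection{A vanishing theorem}

Let $\cO$ be the ring of integers of a finite extension of $\bQ_l$ containing the images of all embeddings of $E$. Let $U = \prod_{x \neq v} U_x \subset G(\bA_F^{\infty, v})$ be an open compact subgroup which is hyperspecial outside $S$, and whose $l$-component $U_l$ is torsion-free. Let $W$ be a finitely generated $\cO$-module with a continuous action of $U_l$. If $U_v \subset G(F_v)$ is open compact, we put
\[ S(U U_v, W) = \{ \varphi : G(F) \backslash G(\bA_F^\infty) \to W \mid \varphi(gk) = k_l^{-1} \varphi(g) \text{ for all } k \in U U_v \}. \]
Since $U_l$ is torsion-free, this is a direct sum of copies of $W$ indexed by the finite set $G(F) \backslash G(\bA_F^\infty) / U U_v$. If $W$ is free over $\cO$, then summation over this set identifies $S(UU_v, W^\vee)$ with the dual of $S(UU_v, W)$. Adjoints of Hecke operators are given by inverting double cosets.

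Let $\bT$ be the tensor product over $\cO$ of the spherical Hecke algebras at the split places outside $S$. Then $S(UI, W)$ is an $\cH \otimes \bT$-module. Call a place $u$ of $E$ \emph{auxiliary} if its residue characteristic splits completely in $E$ and lies below no place of $S$. For such a place, let $D_u \in \bT$ be the Hecke operator whose Satake transform is
\[ \prod_{i \neq j} (X_i / X_j - q_u). \]
It is defined over $\bZ[1/q_u]$, and is unchanged by inverting double cosets. Put $C_u = |\GL_N(k(u))|$ and $C_w = |\GL_N(k(w))|$.

\begin{proposition}\label{prop_vanishing}
Let $u$ be an auxiliary place, let $W$ be free over $\cO$, and let $M = S(UI, W)$. Then $(C_u C_w D_u)^{N^2}$ annihilates $H^a(C^\bullet(M) / l^m)$ for all $a < N-1$ and $m \geq 1$.
\end{proposition}
\begin{proof}
Put $\Lambda = \bZ / l^m$. We first recall the relevant Shimura varieties. Take a division algebra of rank $N$ over $E$ with invariants $\pm 1 / N$ at $w$ and $w^c$, split elsewhere. As $[F : \bQ]$ is even, \cite[Lemma I.7.1]{HT} attaches to it a similitude group $G'$ over $\bQ$ whose unitary group has signature $(1, N-1)$ at one infinite place, is definite at the others, and is quasi-split at all finite places except $v$. Let $X$ be its Shimura variety, with maximal level at $v$ and sufficiently small level $\widetilde{U}$ away from $v$. We assume that $\widetilde{U}$ contains the factor $\bZ_p^\times$ corresponding to similitudes. The variety $X$ is smooth and projective of dimension $N-1$.

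Let $\Omega$ be Drinfeld space of dimension $N-1$ over $E_w$. For the appropriate choice of sign above, the uniformization theorem (\cite[Theorem 6.50, Corollary 6.51]{RZ}; see also \cite{Var98}) gives an isomorphism
\begin{equation}\label{eqn_uniformization}
X^{\mathrm{an}} \cong \widetilde{G}(\bQ) \backslash \big( \Omega \times \widetilde{G}(\bA_\bQ^\infty) / \widetilde{U} G^0 \big) = \coprod_i \Gamma_i \backslash \Omega
\end{equation}
over the completed algebraic closure of $E_w$, compatible with the Hecke correspondences away from $p$. Here $\widetilde{G}$ is an inner form of $G'$ which is compact modulo centre at infinity, has factor $\GL_N(E_w)$ at $v$, and is otherwise locally isomorphic to $G'$. By the Hasse principle, its unitary group is $G$. The $\Gamma_i$ are torsion-free cocompact lattices in $G^0$.

\emph{Step 1: reduction to the groups $\Gamma_i$.} We choose $\widetilde{U}$ to be normalized by $U$, hyperspecial at the prime below $u$, and so small that $U' = \widetilde{U} \cap G(\bA_F^{\infty, v})$ lies in $U$ and acts trivially on $W / l^m$. The terms of $C^\bullet(M) / l^m$ are the modules $\oplus_f S(U K_f, W / l^m)$. The analogous complex at level $U'$ consists of induced $U / U'$-modules, and its invariants are $C^\bullet(M) / l^m$. By the Hochschild--Serre spectral sequence, it suffices to show that $(C_u C_w D_u)^N$ annihilates the cohomology in degrees $a < N-1$ of the complex of $\Lambda$-valued functions on the sets $G(F) \backslash G(\bA_F^\infty) / U' K_f$.

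These sets inject into the sets $\widetilde{G}(\bQ) \backslash \widetilde{G}(\bA_\bQ^\infty) / \widetilde{U} K_f$, because a rational similitude factor which is positive and everywhere a unit equals 1. Restriction and extension by zero exhibit our complex as a $D_u$-stable direct summand of the corresponding complex for $\widetilde{G}$. The latter is the cochain complex of the disjoint union of the quotients of the building by the $\Gamma_i$. Its cohomology is $\oplus_i H^a(\Gamma_i, \Lambda)$.

\emph{Step 2: reduction to $X$.} By (\ref{eqn_uniformization}), there is a spectral sequence
\[ E_2^{a, b} = \oplus_i H^a(\Gamma_i, H^b(\Omega, \Lambda)) \Rightarrow H^{a+b}(X, \Lambda) \]
in geometric \'etale cohomology \cite[\S 5]{SS91}. The spaces $\Gamma_i \backslash \Omega$ are defined over $E_w$, so $G_{E_w}$ acts on the spectral sequence. By the computation of $H^b(\Omega, \Lambda)$ in \cite{SS91}, a Frobenius element acts on row $b$ by the scalar $q^b$. The image of the differential from row $b$ to row 0 is thus killed by $q^b - 1$. It follows that the kernel of the Hecke-equivariant edge map $\oplus_i H^a(\Gamma_i, \Lambda) \to H^a(X, \Lambda)$ is killed by $\prod_{b=1}^{N-1} (q^b - 1)$, which divides $C_w$. It remains to show that $C_u^N D_u^{N-1}$ annihilates $H^a(X, \Lambda)$ when $a < N-1$.

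\emph{Step 3: the Newton stratification at $u$.} Here we follow \cite{Boy19}. Put $H = \GL_N(E_u)$ and $H_0 = \GL_N(\cO_{E_u})$. We may replace $X$ by the moduli space of \cite{HT}, a finite disjoint union of copies of $X$. Let $\overline{X}_n$ be the geometric special fibre of its integral model at $u$ with Drinfeld structure of level $u^n$. We use the following facts from \cite[\S\S III.4, IV.1]{HT}.
\begin{itemize}
\item The models are proper, the model with $n = 0$ is smooth, and $H$ acts on the tower.
\item There is an $H$-stable stratification of $\overline{X}_n$ by the \'etale height $h \in \{0, \dots, N-1\}$ of the one-dimensional Barsotti--Tate group at $u$.
\item The reduced stratum $\overline{X}_n^{(h)}$ is a disjoint union of Igusa varieties of the first kind, indexed by the kernel of the level structure. Each is isomorphic to a finite \'etale cover of $\overline{X}_0^{(h)}$.
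\item The stabilizer of one such tower of Igusa varieties is a parabolic subgroup $P_h \subset H$ with Levi factor $\GL_{N-h} \times \GL_h$. It acts on this tower through the quotient $(\val \circ \det, \mathrm{id}) : P_h \to \bZ \times \GL_h(E_u)$.
\end{itemize}
It follows that $\varinjlim_n H^a_c(\overline{X}_n^{(h)}, \Lambda) = \Ind_{P_h}^H R_h$, for a smooth $\Lambda[\bZ \times \GL_h(E_u)]$-module $R_h$.

The prime below $u$ splits completely in $E$, so $\overline{X}_0^{(N-1)}$ is the locus where the universal abelian variety is ordinary. It is the complement in a proper variety of the zero locus of the Hasse invariant, a section of an ample line bundle, and is therefore affine. The Igusa varieties above it are smooth and affine of dimension $N-1$. Since $a < N-1$, we get $R_{N-1} = 0$.

Now let $h \leq N-2$. The spherical Hecke algebra acts on $(\Ind_{P_h}^H R_h)^{H_0}$ through the constant term along $P_h$, followed by pushforward to the spherical Hecke algebra of $\bZ \times \GL_h(E_u)$. Over $\bZ[1/q_u]$, this last algebra is reduced and torsion-free. Each of its complex points gives a Satake parameter containing that of a character of $\GL_{N-h}(E_u)$, and hence containing two numbers with ratio $q_u$. So $D_u$ maps to zero in this algebra, and annihilates $(\Ind_{P_h}^H R_h)^{H_0}$. If $\varphi$ is an $H_0$-fixed vector in a subquotient of $\Ind_{P_h}^H R_h$, then averaging shows that $C_u \varphi$ lifts to an $H_0$-fixed vector. Thus $C_u D_u \varphi = 0$.

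The stratification gives $R = \varinjlim_n H^a(\overline{X}_n, \Lambda)$ a filtration whose graded pieces are subquotients of the modules $\Ind_{P_h}^H R_h$, $0 \leq h \leq N-2$. Hence $(C_u D_u)^{N-1}$ annihilates $R^{H_0}$. Let $X_n$ be the generic fibre at level $u^n$. By smooth and proper base change, the pullback $H^a(X, \Lambda) \to \varinjlim_n H^a(X_n, \Lambda)$ factors through $R^{H_0}$ and the $H$-equivariant specialization map. Taking traces shows that the kernel of this pullback is killed by $C_u$. So $C_u^N D_u^{N-1}$ annihilates $H^a(X, \Lambda)$, as required.
\end{proof}

\section{Limits of automorphic Galois representations}\label{sec_limits}

We keep the assumptions of \S \ref{sec_unitary}. For $m \in \bZ$, let $\cS_m$ be the set of homomorphisms $\rho : G_E \to \GL_n(\Qlb)$, with $n \geq 1$ arbitrary, which are isomorphic to $r_\iota(\pi |\cdot|^{(n-m)/2})$ for some $\pi$ satisfying the following conditions:
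\begin{itemize}
\item $\pi$ is a conjugate self-dual cuspidal representation of $\GL_n(\bA_E)$, and $\pi |\cdot|^{(n-m)/2}$ is regular algebraic.
\item $\pi$ is unramified outside $S$, and $\pi_w \cong \St_n(\xi)$ for an unramified character $\xi$.
\end{itemize}
The eigenvalues of $\rho(\Frob_w)$ are then $\alpha(\rho), q\alpha(\rho), \dots, q^{n-1}\alpha(\rho)$, where
\begin{equation}\label{eqn_alpha}
\alpha(\rho) = \iota^{-1}( \xi(\varpi_w) q^{(m-n)/2} ) \in \Zlb^\times.
\end{equation}
Applying Lemma \ref{lem_bounded_loss} to $\det \rho$ shows that $\log \alpha(\rho) \in V_w$. Let $\overline{\cS}_m$ be the set of homomorphisms to $\GL_n(\Qlb)$ which are uniform limits of elements of $\cS_m$. It is closed under conjugation and uniform limits, and therefore under semisimplification.

\begin{theorem}\label{thm_limit}
Let $\rho_1, \dots, \rho_k \in \cS_m$ have ranks $n_1, \dots, n_k$, let $\psi_1, \dots, \psi_k \in \Psi(E)$, and put $\beta_i = \alpha(\rho_i) \psi_i(\Frob_w)$. Suppose that $\beta_i = q^{n_{i+1}} \beta_{i+1}$ for $1 \leq i < k$. Then $\rho = \oplus_i \rho_i \otimes \psi_i$ lies in $\overline{\cS}_m$.
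\end{theorem}

The essential case is $k = 2$ and $m = N = n_1 + n_2$. We place ourselves in this case for the next two lemmas.

\begin{lemma}\label{lem_generic}
There is an auxiliary place $u$ such that no two eigenvalues of $\rho(\Frob_u)$ have ratio $q_u$.
\end{lemma}
\begin{proof}
Let $\psi = \psi_1 / \psi_2$. By (\ref{eqn_alpha}), we have $|\iota \psi(\Frob_w)| = q^{N/2}$. Let $\widetilde{E}$ be the Galois closure of $E / \bQ$, and let $Z \subset \GL_{n_1} \times \GL_{n_2} \times \bG_m \times \bG_m$ be the Zariski closure of the image of $G_{\widetilde{E}}$ under $(\rho_1, \rho_2, \epsilon^{-1}, \psi)$.

We claim that $Z$ contains the last factor $\bG_m$. If not, a positive power of $\psi|_{G_{\widetilde{E}}}$ lies in the Tannakian category generated by $\rho_1$, $\rho_2$ and $\epsilon$. It is then Hodge--Tate, so comes from an algebraic Hecke character. This character is conjugate self-dual, hence unitary, contradicting $|\iota \psi(\Frob_w)| \neq 1$.

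Consider the points $(g_1, g_2, a, b) \in Z$ such that no two of the $N$ eigenvalues of $b g_1 \oplus g_2$ have ratio $a$. They form a Zariski open subset. It is non-empty: at an unramified Frobenius element, temperedness gives the condition for pairs of eigenvalues in the same block, and we can then vary $b$. The Frobenius elements of $\widetilde{E}$ at places over totally split primes are dense in $Z$, even after finitely many are removed. The lemma follows.
\end{proof}

Using Lemma \ref{lem_algebraic}, we choose algebraic characters $\psi_{i, j}$ converging to $\psi_i$ such that for every $j$ and every $\tau \in \Phi$, the Hodge--Tate weights of $\rho_1 \otimes \psi_{1, j}$ are all less than those of $\rho_2 \otimes \psi_{2, j}$. Let $\pi_{1, j}$ and $\pi_{2, j}$ be the corresponding conjugate self-dual cuspidal representations. Their sum is regular algebraic, and has a descent $\sigma_j$ to $G$ by Proposition \ref{prop_classification}. The next lemma is a form of Hida's bound on the rank of ordinary parts.

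\begin{lemma}\label{lem_bounded_rank}
There are a subgroup $U$ as in \S \ref{sec_unitary}, lattices $W_j$ in algebraic representations, and $\cH \otimes \bT$-module direct summands $M_j \subset S(UI, W_j)$ of bounded $\cO$-rank, such that $\sigma_j$ contributes to $M_j \otimes \Qlb$.
\end{lemma}
\begin{proof}
Let $P \subset \GL_N$ be the standard parabolic subgroup of type $(n_1, n_2)$. The twisting characters have bounded conductor. We can therefore choose $U$ independently of $j$ so that $\sigma_j^{UI} \neq 0$, and so that $U_l$ is a principal congruence subgroup whose intersection with the Levi factor of $P$ fixes a non-zero vector in the inducing representation $\pi_{1, j} \otimes \pi_{2, j}$ at $l$.

Write the Hodge--Tate weights of $r_\iota(\sigma_j)$ at $\tau \in \Phi$ as $\lambda_{\tau, i} + N - i$, with $\lambda_{\tau, 1} \geq \dots \geq \lambda_{\tau, N}$. Let $W_j$ be the tensor product over $\tau \in \Phi$ of the Weyl modules over $\cO$ of highest weight $\lambda_\tau$. Then $S(UI, W_j) \otimes \Qlb$ is the sum of the spaces $\iota^{-1} (\sigma^\infty)^{UI}$ over the automorphic representations $\sigma$ with $\sigma_\infty \cong \sigma_{j, \infty}$ \cite[\S 3.3]{CHT}.

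Let $t \in G(F \otimes \bQ_l)$ be the element equal to $\operatorname{diag}(l \cdot 1_{n_1}, 1_{n_2})$ at each $l$-adic place. It acts on the weight spaces of $W_j$ by powers of $l$, the least exponent being $\nu = \sum_{\tau \in \Phi} \sum_{i > n_2} \lambda_{\tau, i}$. So $T = l^{-\nu} [U_l t U_l]$ preserves $S(UI, W_j)$. Let $M_j$ be the image of the idempotent $\lim_n T^{n!}$.

The $l^\nu$-eigenspace of $t$ in $W_j[1/l]$ is an irreducible representation of the Levi factor of $P$. Its dimension $d$ depends only on the differences between the Hodge--Tate weights of $\rho_1$ and on those between the weights of $\rho_2$, so not on $j$. Modulo the maximal ideal of $\cO$, the endomorphism $l^{-\nu} t$ of $W_j$ has rank $d$. Write $S(UI, W_j) = W_j^h$, with $h$ independent of $j$. Then $T$ is a sum of $h \cdot [U_l t U_l : U_l]$ maps, each of which factors through $l^{-\nu} t : W_j \to W_j$. The rank of $M_j$ is thus at most $d h [U_l t U_l : U_l]$.

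It remains to see that $T$ has a unit eigenvalue on $\iota^{-1} \sigma_{j, l}^{U_l}$. By Jacquet's lemma \cite[\S\S 3.3, 4.1]{Cas}, this space surjects onto the corresponding invariants in the Jacquet module along $P$, where $[U_l t U_l]$ acts as $\delta_P(t)^{-1} t$. The Jacquet module has $\delta_P^{1/2} \otimes \pi_{1, j} \otimes \pi_{2, j}$ as a quotient. Hence $[U_l t U_l]$ has the eigenvalue $\iota^{-1}(l^{[F : \bQ] n_1 n_2 / 2} \omega(l))$, where $\omega$ is the product of the local central characters of $\pi_{1, j}$ at the places induced by $\Phi$.

The character $\det(\rho_1 \otimes \psi_{1, j})$ corresponds to the central character of $\pi_{1, j}$ multiplied by $|\cdot|^{n_1 (1-N)/2}$. The sum of its Hodge--Tate weights over $\Phi$ is $\nu + [F : \bQ] n_1 (n_1 - 1) / 2$. Since it takes unit values,
\[ \val_l(\iota^{-1} \omega(l)) + [F : \bQ] n_1 (N-1) / 2 = \nu + [F : \bQ] n_1 (n_1 - 1) / 2. \]
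Our eigenvalue therefore has valuation $\nu$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_limit}]
We begin with the case $k = 2$, $m = N$, keeping the above notation.

\emph{Step 1: passage to the limit.} We can write
\[ M_j \otimes \Qlb \cong \bigoplus_{b \in B} \iota^{-1} \sigma_{j, b, v}^I, \]
where the $\sigma_{j, b}$ are automorphic representations of $G(\bA_F)$, unramified outside $S$ and not necessarily distinct, and $\bT$ acts on the $b$-th summand by a character $x_{j, b}$. After passing to a subsequence, we may assume that $B$ and the rank of $M_j$ are independent of $j$, and that $\sigma_{j, b_0} = \sigma_j$ for a fixed $b_0 \in B$.

The values of $x_{j, b}$ generate an extension of $\bQ_l$ of bounded degree. This extension contains the traces of the semisimple representation $r_\iota(\sigma_{j, b})$, which is therefore also defined over an extension of bounded degree. There are finitely many such extensions. After enlarging $\cO$, we can thus choose models $r_{j, b} : G_E \to \GL_N(\cO)$ of all the $r_\iota(\sigma_{j, b})$. By Hermite's theorem, only finitely many homomorphisms from $G_E$ to a given finite group are unramified outside $S$. Choose bases of the $M_j$, and note that $\cH \otimes \bT$ is a countably generated $\cO$-module. After passing to a further subsequence, we may assume that:
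\begin{itemize}
\item The matrices of each element of $\cH \otimes \bT$ on the $M_j$ converge, defining an $\cH \otimes \bT$-module $M_\infty$.
\item For each $b$, the $r_{j, b}$ converge uniformly to a homomorphism $r_b$, the $x_{j, b}$ converge to a character $x_b$, and the characters of $\cH$ on $\iota^{-1} \sigma_{j, b, v}^I$ converge to a function $\Theta_b$.
\end{itemize}
Put $x = x_{b_0}$, the system of eigenvalues associated to $\rho$, and let $B_x = \{ b \in B \mid x_b = x \}$. If $b \in B_x$, then $r_b$ has semisimplification $\rho$. Let $M$ be the generalized $x$-eigenspace in $M_\infty \otimes \Qlb$. For $h \in \cH$ and $t \in \bT$ we have $\tr(ht \mid M_\infty) = \sum_b x_b(t) \Theta_b(h)$. By linear independence of characters of $\bT$, the character of $\cH$ on $M$ is $\sum_{b \in B_x} \Theta_b$. In particular $M \neq 0$.

\emph{Step 2: $H^{N-2}(M) = H^{N-2}(M^\vee) = 0$.} Choose $u$ as in Lemma \ref{lem_generic}, and put $D = (C_u C_w D_u)^{N^2}$. Then $x(D) \neq 0$, so $D$ is invertible on $M$. It suffices for the first assertion to show that $D$ annihilates $H^{N-2}(M_\infty[1/l])$.

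Let $\varphi = (\varphi_f)_f$ be a cocycle. Use our bases to identify $M_j$ with $M_\infty$ as $\cO$-modules, and let $\varphi_j$ be obtained by applying the idempotents $e_f$ of $M_j[1/l]$ to the $\varphi_f$. After scaling $\varphi$, we have $\varphi_j \in C^{N-2}(M_j)$ for all $j$. Moreover $\varphi_j \to \varphi$, and $d \varphi_j \in l^{m_j} C^{N-1}(M_j)$ with $m_j \to \infty$. By Proposition \ref{prop_vanishing}, there are cochains $\varphi_j' \in C^{N-3}(M_j)$ such that $D \varphi_j \equiv d \varphi'_j \bmod l^{m_j}$. Any limit point $\varphi'$ of the $\varphi'_j$ lies in $C^{N-3}(M_\infty)$ and satisfies $d \varphi' = D \varphi$.

The same argument applies to the dual modules $M_j^\vee$, which are direct summands of $S(UI, W_j^\vee)$ and converge to $M_\infty^\vee$. Since $D$ is its own adjoint, this gives the second assertion.

\emph{Step 3: the local components at $v$.} Suppose that for some $b \in B_x$, the representation $\sigma_{j, b, v}$ is a twist of $\St_N$ for infinitely many $j$. The twist is unramified, as there are $I$-fixed vectors. The base change of $\sigma_{j, b}$ is then cuspidal, so $r_{j, b} \in \cS_N$. It follows that $r_b$, and hence $\rho$, lies in $\overline{\cS}_N$. We therefore assume that there is no such $b$, and derive a contradiction.

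Let $b \in B_x$. The eigenvalues of $r_b(\Frob_w)$ are the distinct numbers $q^i \beta_2$, $0 \leq i < N$. The monodromy operator of $r_b$ is non-zero on the $q^i \beta_2$-eigenline for $i \neq 0, n_2$, since this is true for its semisimplification $\rho$. Inertia at $w$ acts unipotently under each $r_{j, b}$, so the monodromy operators of the $r_{j, b}$ converge to that of $r_b$. For $j$ large, $r_{j, b}(\Frob_w)$ thus has distinct eigenvalues $\beta_{j, i}$ tending to $q^i \beta_2$, and monodromy is non-zero on the $\beta_{j, i}$-eigenline for $i \neq 0, n_2$. For these $i$, the number $q^{-1} \beta_{j, i}$ is also an eigenvalue, and so equals $\beta_{j, i-1}$.

Since $\sigma_{j, b, v}$ is not a twist of $\St_N$, local-global compatibility now gives
\[ \sigma_{j, b, v} \cong \St_{n_1}(\xi_{1, j}) \boxplus \St_{n_2}(\xi_{2, j}) \]
for $j$ large. Here the $\xi_{i, j}$ are unramified, and the numbers $\iota^{-1} \xi_{1, j}(\varpi_w)$, $\iota^{-1} \xi_{2, j}(\varpi_w)$ converge to limits with ratio $\iota^{-1} q^{N/2}$.

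If the ratio equals its limit for infinitely many $j$, then $\Theta_b$ is the character of a nearly Steinberg representation, by Proposition \ref{prop_local}. Otherwise $\sigma_{j, b, v}$ is the full induced representation for $j$ large. The trace of an element of $\cH$ on this is a Laurent polynomial in the $\xi_{i, j}(\varpi_w)$. So $\Theta_b$ is the character of the limiting induced representation, which has one Steinberg and one nearly Steinberg constituent. Thus $M$ satisfies the hypotheses of Lemma \ref{lem_local}, contradicting Step 2. This settles the case $k = 2$, $m = N$.

\emph{Step 4: the general case.} Since $E / F$ is everywhere unramified, the quadratic character of $E / F$ extends to a Hecke character $\mu$ of $E$ which is unramified outside $l$ and has infinite components $z \mapsto z / |z|$. (These requirements are compatible because the only root of unity congruent to 1 modulo $l^2$ is 1.) Twisting by $r_\iota(\mu |\cdot|^{-1/2})$ is a bijection $\cS_m \to \cS_{m+1}$ which multiplies each $\alpha(\rho)$ by the same constant. The theorem therefore holds for $k = 2$ and all $m$. For $k = 1$ it follows from Lemma \ref{lem_algebraic}.

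For $k > 2$ we use induction. We can write $(\rho_1 \otimes \psi_1) \oplus (\rho_2 \otimes \psi_2)$ as a uniform limit of homomorphisms $\rho'_j \in \cS_m$. Taking traces of $\Frob_w$ shows that $z_j = \beta_2 / \alpha(\rho'_j)$ tends to 1. Also $\log z_j \in V_w$. For $j$ large, Lemma \ref{lem_bounded_loss} gives characters $\psi'_j \in \Psi(E)$ with $\psi'_j(\Frob_w) = z_j$, which tend uniformly to 1. By induction,
\[ (\rho'_j \otimes \psi'_j) \oplus (\rho_3 \otimes \psi_3) \oplus \dots \oplus (\rho_k \otimes \psi_k) \in \overline{\cS}_m. \]
These homomorphisms converge uniformly to $\rho$, so $\rho \in \overline{\cS}_m$.
\end{proof}

\section{Congruences modulo an arbitrary ideal}\label{sec_main}

We drop the assumptions of \S \ref{sec_unitary}. Let $E$ be any CM field, let $w \nmid l$ be a finite place, and let $N = n_1 + \dots + n_k$. For each $i$, let $\pi_i$ be a conjugate self-dual cuspidal representation of $\GL_{n_i}(\bA_E)$ such that $\pi_i |\cdot|^{(n_i - N)/2}$ is regular algebraic and $\pi_{i, w} \cong \St_{n_i}(\xi_i)$ with $\xi_i$ unramified. Fix models $\rho_i : G_E \to \GL_{n_i}(\Zlb)$ of the representations $r_\iota(\pi_i |\cdot|^{(n_i - N)/2})$.

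Let $\fa \subset \fm$ be a non-zero ideal, and $E' / E$ a CM extension. We say that \emph{the level can be raised modulo $\fa$ over $E'$} if there are a place $w' | w$ and a RACSDC representation $\Pi$ of $\GL_N(\bA_{E'})$ with the following properties:
\begin{itemize}
\item A conjugate of $r_\iota(\Pi)$ takes values in $\GL_N(\Zlb)$ and is congruent modulo $\fa$ to $(\rho_1 \oplus \dots \oplus \rho_k)|_{G_{E'}}$.
\item $\Pi_{w'}$ is an unramified twist of $\St_N$.
\item $\Pi$ is unramified at each finite place not dividing $l w' w'^c$ at which the base changes $\pi_{i, E'}$ are all unramified.
\end{itemize}

\begin{theorem}\label{thm_main}
\begin{enumerate}
\item If \textup{(\ref{eqn_LR})} holds modulo $\fa$, then the level can be raised modulo $\fa$ over a $w$-split soluble CM extension of $E$.
\item There is an integer $e = e(E, w, l)$ such that if \textup{(\ref{eqn_LR})} holds modulo $l^e \fa$, then the level can be raised modulo $\fa$ over a $w$-split biquadratic CM extension of $E$. It can then be raised over $E$ itself if $E / F$ is everywhere unramified, $E$ contains an imaginary quadratic field in which $l$ and $p$ split, and the $\pi_i$ are unramified at the inert places.
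\item Without assuming \textup{(\ref{eqn_LR})}, the level can be raised modulo $\fa$ over some soluble CM extension of $E$.
\item Let $d = \prod_{i=1}^N (q^i - 1)$, and suppose that $\fa \subset d^4 \fm$. If the level can be raised modulo $\fa$ over a $w$-split CM extension of $E$, then \textup{(\ref{eqn_LR})} holds modulo $d^{-2} \fa$ for some ordering of the $\pi_i$.
\end{enumerate}
\end{theorem}
\begin{proof}
Define $\alpha_i = \alpha(\rho_i)$ by (\ref{eqn_alpha}) with $m = N$, and put $z_i = q^{n_{i+1} + \dots + n_k} \alpha_k / \alpha_i$. The left-hand side of (\ref{eqn_LR}) is $\alpha_i / (q^{n_{i+1}} \alpha_{i+1})$. So (\ref{eqn_LR}) holds modulo an ideal if and only if all the $z_i$ are congruent to 1 modulo that ideal. The $z_i$ are unchanged by $w$-split base change.

We first make a general observation. Suppose given a $w$-split soluble CM extension $E'' / E$, a place $w'' | w$, and characters $\psi_i \in \Psi(E'')$ such that
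\begin{equation}\label{eqn_psi}
\psi_i(\Frob_{w''}) = z_i, \qquad \psi_i \equiv 1 \bmod \fa.
\end{equation}
Let $E_1$ be an imaginary quadratic field which is split at $l$, at $p$, and at every prime above which $E''$ or some $\pi_i$ is ramified. Then $E' = E'' E_1$ satisfies the assumptions of \S \ref{sec_unitary}, for a place $w' | w''$ and the set $S$ of places lying above $l$, below $w'$, or below a ramified place of some $\pi_{i, E'}$. By Theorem \ref{thm_limit}, the homomorphism $\oplus_i (\rho_i \otimes \psi_i)|_{G_{E'}}$ is a uniform limit of elements of $\cS_N$. It is congruent to $\oplus_i \rho_i|_{G_{E'}}$ modulo $\fa$, and $\fa$ is open. Hence the level can be raised modulo $\fa$ over $E'$.

Now fix an imaginary quadratic field $E_0 \not\subset E$ in which $l$ and $p$ split. The places of $E E_0$ above $w$ are split over its maximal totally real subfield.

For (1), choose $r \geq 2$ with $l^r \in \fa$, and apply Proposition \ref{prop_lossless} over $E E_0$ to each $z_i$. Let $E''$ be the Galois closure over $E$ of the compositum of the resulting fields. After conjugating the resulting characters by elements of $G_{E E_0}$, we may assume that the distinguished places all lie below one place $w''$ of $E''$. Then (\ref{eqn_psi}) holds, since $z_i^\bZ (1 + l^r \Zlb) \subset 1 + \fa$.

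For (2), apply Lemma \ref{lem_bounded_loss} over $E'' = E E_0$. Its first part shows that the $\log z_i$ lie in $V_{w''}$, and its second part gives characters satisfying (\ref{eqn_psi}). The constant $e$ does not depend on the $\pi_i$, since $E_0$ does not. We may choose $E_1 \not\subset E''$, and then $E' = E E_0 E_1$ is biquadratic over $E$. Under the additional hypotheses, Lemma \ref{lem_bounded_loss} and Theorem \ref{thm_limit} apply directly over $E$.

For (3), choose $f \geq 1$ such that $z_i^f \equiv 1 \bmod \fa$ for all $i$. Take a soluble CM extension of $E$ with a place above $w$ whose residue degree is divisible by $f$. Base change raises each $z_i$ to the power of this residue degree, so (1) applies over this extension. We then pass to the Galois closure over $E$, and apply the observation above over that field.

For (4), let $P(X)$ be the characteristic polynomial of $\Frob_w$ on $\oplus_i \rho_i$. By hypothesis, $P(X) \equiv \prod_{i=0}^{N-1} (X - q^i \alpha) \bmod \fa$ for some unit $\alpha$. For $0 \leq i < N$, it follows that $P(q^i \alpha) \in \fa$ and that $P'(q^i \alpha)$ divides $d^2$. By Hensel's lemma, $P$ has a root $y_i \equiv q^i \alpha \bmod d^{-2} \fa$. The numbers $1, q, \dots, q^N$ are distinct modulo $d^{-2} \fa \subset d^2 \fm$. So $y_0, \dots, y_{N-1}$ are all the roots of $P$, and $q y_i = y_j$ implies $j = i + 1$. The sets $\{ \alpha_i, q \alpha_i, \dots, q^{n_i - 1} \alpha_i \}$ therefore cut the sequence $y_0, \dots, y_{N-1}$ into consecutive blocks. Listing the $\pi_i$ from the last block to the first gives $\alpha_i \equiv q^{n_{i+1}} \alpha_{i+1} \bmod d^{-2} \fa$, which is (\ref{eqn_LR}).
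\end{proof}

\end{document}
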